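# THE BEST CONSTANT IN GROMOV'S CONJECTURE ON MEAN CONVEX DOMAINS

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Gromov conjectured that a domain in $\mathbf R^n$ whose boundary has mean curvature at least $n-1$ can be mapped into an $(n-2)$-dimensional subset of itself with bounded displacement. He expected the best bound to be $1$. We prove the conjecture with the bound $1$ in all sufficiently large dimensions. If the map may take values in $\mathbf R^n$, we obtain the bound $1$ for every $n\ge4$. The unit ball shows that both results are optimal. The proofs adapt the plurisubharmonic functions of Harvey and Lawson, with traces of Hessians computed in a Lorentzian metric.

**TABLE OF CONTENTS**

0. Introduction.
1. Plurisubharmonicity along Seams.
2. Exits and Barriers.
3. Exits of Small Diameter.
4. Inscribed Balls of Radius Close to One.
5. Collapsing to Codimension Two.

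## 0. Introduction.

Throughout, $X\subsetneq\mathbf R^n$ is a closed connected domain with smooth boundary, possibly unbounded, and its mean curvature satisfies
$$H_{\partial X}\ \ge\ n-1. \tag{0.1}$$
Equality holds for the unit ball. The following is Conjecture 2 in [G].

**CONJECTURE (Gromov).** *There is a continuous map $R:X\to X$ whose image has dimension at most $n-2$ and which satisfies $|R(x)-x|\le c_n$. The expected best constant is $c_n=1$.*

This paper concerns the value of the constant. Our main result confirms Gromov's expectation in high dimensions.

**THEOREM 5.3.** *There is an $n_0$ such that for $n\ge n_0$ there is a homotopy $R_t:X\to X$, with $R_0=\mathrm{id}$ and $R_1(X)$ contained in an $(n-2)$-dimensional polyhedron, satisfying*
$$|R_t(x)-x|\le1\qquad\text{for all } x,t.$$
*The inequality is strict unless $X$ is a unit ball.*

When the image is allowed to leave $X$, we reach all dimensions $n\ge4$, and thin domains get a better bound. Let $d$ denote the distance to $\partial X$. Unless $X$ is a unit ball, $d<1$ on $X$, so one may take $a=1$ below.

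**THEOREM 5.2.** *Let $n\ge4$ and $0<a\le1$, and suppose $2d-d^2<a^2$ on $X$. Then there is a continuous map $R$ from $X$ to an $(n-2)$-dimensional polyhedron in $\mathbf R^n$ with $|R(x)-x|<a$ for all $x$.*

Thus for $n\ge4$ the Alexandrov $(n-2)$-width of $X$, that is, the infimum of the displacements of such maps, is at most that of the unit ball. Each fibre of $R$ lies in a unit ball, so the Urysohn $(n-2)$-width for the euclidean distance is at most $2$.

We do not obtain the constant $1$ for self-maps when $3\le n<n_0$, nor for maps into $\mathbf R^3$. The number $n_0$ given by the proof is very large, and we have not estimated it.

**EARLIER WORK.**

Sha [Sh] and Wu [Wu] showed that a compact, strictly mean convex domain has the homotopy type of an $(n-2)$-complex. This gives no control of displacement. Gromov [G, §1] proved a sharp homological statement, namely a filling radius bound in codimension two. Wang and Zhu [WZ] bounded the Urysohn $1$-width for $n=3$ by an explicit, non-sharp constant, and their result allows non-negative Ricci curvature. The parallel width conjecture for complete manifolds of uniformly positive scalar curvature is proved in the preprint [O], with a constant depending on $n$. None of these results gives the displacement $1$.

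**PLURISUBHARMONICITY.**

Harvey and Lawson [HL₁] test a Hessian only through its traces on a distinguished family of planes. They convert convexity of a boundary on these planes into plurisubharmonicity of a function of the boundary distance, and this restricts the topology of the domain. For (0.1) the planes are the hyperplanes, and the usual function is $-\log d$ (see [HL₂]).

For the sharp constant we use instead
$$\Psi_z(x)=(1-d(x))^2-|x-z|^2,\qquad z\in\mathbf R^n. \tag{0.2}$$
The euclidean traces of its Hessian can be negative. However, along the set where two parts of $\partial X$ are equally near, its trace in the metric $|dx|^2-(dd)^2$ is non-negative in a barrier sense (Theorem 1.4). This is the metric induced on the graph of $d$ in Minkowski space.

**EXITS.**

Suppose a point $y$ has several nearest boundary points. The resulting maximum principle shows that the segments from $y$ to these points can be deformed into one another, through paths in $X$ from $y$ to $\partial X$, inside the unit ball about $y$ (Theorem 2.6). In high dimensions the paths can be given diameter less than $1$ (Theorem 3.1). These paths let us push a fine graph out of $X$, and the complement of the graph retracts onto an $(n-2)$-complex.

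Several ingredients are classical. The comparison of two boundary points goes back to Frankel [F] and Lawson [L]. The Lorentzian trace is the one used for trapped surfaces [P]. The smoothing of a maximum in Section 3 is that of [HL₁, Proposition 1.5]. The use of dual skeleta comes from engulfing [St].

## 1. Plurisubharmonicity along Seams.

Write $\Omega=\operatorname{int}X$, and put
$$d=\operatorname{dist}(\cdot,\mathbf R^n-\Omega),\qquad r=1-d.$$
Balls $B(z,a)$ are open. A **foot** of $x\in\Omega$ is a point $b\in\partial X$ with $|x-b|=d(x)$. Its **direction** is $\nu=(b-x)/d(x)$.

At a foot of $x$ the principal curvatures satisfy $\kappa_j\le1/d(x)$. Hence $d\le1$ by (0.1). If $d(x)=1$, the strong maximum principle shows that $X$ is the closed unit ball about $x$ (see [G, §1]). **We exclude this case in Sections 1–4**, so that $0<r\le1$.

**LEMMA 1.1.** *Let $b$ be a foot of $x$ with direction $\nu$, let $E$ be a neighborhood of $b$ in $\partial X$, and let $\eta>0$. There is a smooth function $\tilde r\le1-\operatorname{dist}(\cdot,E)$ near $x$ such that, at $x$,*
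$$\tilde r=r,\qquad \nabla\tilde r=\nu,\qquad \operatorname{Hess}\tilde r(\nu,\cdot)=0,\qquad \Delta\tilde r\ge\frac{n-1}{r}-\eta .$$

**Proof.** Take a small hypersurface $S$ tangent to $\partial X$ at $b$, with the same principal directions and with curvatures $k_j=\kappa_j-\eta'$, where $\eta'>0$. Near $b$ it lies outside $\Omega$. Since $d(x)k_j<1$, the function $\tilde r=1-\operatorname{dist}(\cdot,S)$ is smooth near $x$. A shortest segment from a point near $x$ to $S$ meets $\partial X$ near $b$. This gives $\tilde r\le1-\operatorname{dist}(\cdot,E)$.

On $\nu^\perp$ the Hessian of $\tilde r$ has eigenvalues $k_j/(1-dk_j)$. The function $k\mapsto k/(1-dk)$ is convex and increasing for $k<1/d$. Apply Jensen's inequality and (0.1), and take $\eta'$ small. ∎

**DEFINITION 1.2.** For a vector $v$ with $|v|<1$, set $g_v(\xi,\xi)=|\xi|^2-\langle v,\xi\rangle^2$. Given a symmetric form $A$ and a hyperplane $P$, let $\operatorname{tr}^v_PA$ be the trace of $A|_P$ with respect to $g_v|_P$. A smooth function $f$ is **strictly $v$-plurisubharmonic** at a point if $\operatorname{tr}^v_P\operatorname{Hess}f>0$ there for every hyperplane $P$.

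If $p$ is the orthogonal projection of $v$ onto $P$, then
$$\operatorname{tr}^v_PA=\operatorname{tr}_PA+\frac{A(p,p)}{1-|p|^2}. \tag{1.1}$$

**DEFINITION 1.3.** Suppose the feet of $x\in\Omega$ are partitioned into two non-empty compact sets $F_1,F_2$. Choose disjoint compact neighborhoods $E_i$ of $F_i$ in $\partial X$. The associated **seam** is the germ at $x$ of the set of points having a foot in $E_1$ and a foot in $E_2$.

A seam need not be smooth. The next result says that $\Psi_z$ nevertheless behaves like a subharmonic function on it.

**THEOREM 1.4.** *Let $q$ be smooth near $x$, and suppose the restriction of $\Psi_z-q$ to a seam has a local maximum at $x$. Set*
$$v=\frac{x-z+\tfrac12\nabla q(x)}{r(x)}, \tag{1.2}$$
*and assume $|v|<1$. Then $v$ is a convex combination of two foot directions at $x$, and $-q$ is not strictly $v$-plurisubharmonic at $x$.*

**Proof.** Add a constant to $q$ so that the maximum is $0$, and put $\rho=(|\cdot-z|^2+q)^{1/2}$. Then $\rho(x)=r(x)$, $\nabla\rho(x)=v$, and $r\le\rho$ on the seam. Let $r_i=1-\operatorname{dist}(\cdot,E_i)$. Near $x$ we have $r=\max(r_1,r_2)$, and the seam is $\{r_1=r_2\}$. We claim that
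$$\min(r_1,r_2)\le\rho\qquad\text{near }x. \tag{1.3}$$

Take $x'$ near $x$, say with $r_1(x')>r_2(x')$. Move from $x'$ at unit speed towards a nearest point of $E_2$. Then $r_2$ increases at rate $1$. The directions of $F_1$ and $F_2$ form disjoint compact sets, so near $x$ the function $r_1$ increases at a rate at most $1-c$, for a fixed $c>0$. We therefore reach the seam within time $(r_1-r_2)(x')/c$, which tends to $0$ as $x'\to x$. Since $|\nabla\rho|<1$, the function $r_2-\rho$ increases along the way. It is non-positive on arrival, which proves (1.3).

Choose a foot in each $F_i$, with direction $\nu_i$, and let $\tilde r_i\le r_i$ be given by Lemma 1.1. The smooth functions $f_i=\tilde r_i-\rho$ vanish at $x$, have non-zero gradients $\nu_i-v$ there, and are never both positive near $x$. Their gradients must point in opposite directions. Hence
$$v=\theta\nu_1+(1-\theta)\nu_2\qquad\text{for some } 0<\theta<1.$$

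Let $P=(\nu_1-\nu_2)^\perp$. On $P$ we have
$$\theta\operatorname{Hess}f_1+(1-\theta)\operatorname{Hess}f_2\le0. \tag{1.4}$$
Indeed, if this failed for $\xi\in P$, we could choose $\zeta$ with $\operatorname{Hess}f_i(\xi,\xi)+\langle\nabla f_i,\zeta\rangle>0$ for both $i$. Both functions would then be positive at $x+t\xi+\frac12t^2\zeta$ for small $t\neq0$.

For $\xi\in P$ we have $\langle\xi,\nu_i\rangle=\langle\xi,v\rangle$. So orthogonal projection is an isometry from $(P,g_v)$ onto $\nu_i^\perp$, and
$$\operatorname{tr}^v_P\operatorname{Hess}\tilde r_i=\Delta\tilde r_i .$$
Take the trace of (1.4) and let $\eta\to0$ in Lemma 1.1. This gives $\operatorname{tr}^v_P\operatorname{Hess}\rho\ge(n-1)/r$. Finally, $\operatorname{Hess}q=2r\operatorname{Hess}\rho-2g_v$ at $x$, so $\operatorname{tr}^v_P\operatorname{Hess}q\ge0$. ∎

**EXAMPLE 1.5.** The model case, although it has an edge, is the intersection of the unit balls centered at $\pm(1-t)e_n$. Here $d(0)=t$. The seam is a flat disc of radius $\sqrt{2t-t^2}$, and $\Psi_0$ is constant on it.

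## 2. Exits and Barriers.

Fix $y\in\Omega$. An **exit** is a path in $X$ from $y$ to $\partial X$. Spaces of paths carry the uniform topology, and $*$ denotes concatenation. In this section $\mathcal E$ is a set of exits defined by a condition on their images.

**DEFINITION 2.1.** A path $\sigma$ in $X$ from $y$ to $x\in\Omega$ is **split** if the exits $\sigma*[x,b]$, for $b$ a foot of $x$, all belong to $\mathcal E$ but do not all lie in one path component of $\mathcal E$.

Our aim is to prove that the constant path is not split. Otherwise we shall move the endpoint of a split path until we reach a contradiction. The next definition describes how the path follows its endpoint.

Note first that if $b$ is a foot of $x$, then $[x,b)$ lies in $\Omega$ and $[x,b]$ is transverse to $\partial X$. So $[x',b']\subset X$ for all $(x',b')\in\Omega\times\partial X$ near $(x,b)$.

**DEFINITION 2.2.** Let $O\subset\Omega$ be open, with a base point $x_0$. A **rule** on $O$ assigns continuously to each path $\gamma$ in $O$ starting at $x_0$ a path $T\gamma$ in $X$ from $y$ to $\gamma(1)$. We require that, for each $x\in O$ and each foot $b$ of $x$,
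$$T\gamma*[\gamma(1),b']\in\mathcal E$$
whenever $(\gamma(1),b')$ lies in some fixed neighborhood of $(x,b)$ in $O\times\partial X$.

**DEFINITION 2.3.** Let $U\subset\mathbf R^n$ be bounded and open, let $q$ be smooth near $\overline U$, and set
$$K=\{x\in X\cap\overline U:\ \Psi_z(x)\ge q(x)\}.$$
We call $q$ a **barrier** on $U$, with center $z$, if at each $x\in K\cap U\cap\Omega$ the vector $v$ of (1.2) satisfies:

(i) $|v|<1$;

(ii) if $v$ is a convex combination of foot directions at $x$, then $-q$ is strictly $v$-plurisubharmonic at $x$.

**THEOREM 2.4. (The Maximum Principle).** *Let $q$ be a barrier on $U$, and let $T$ be a rule on an open set $O\supset K\cap\Omega$ with base point $x_0\in K$. If $T$ sends the constant path to a split path, then $T\gamma$ is split for some $\gamma$ ending in $K\cap\partial U$.*

**Proof.** For a foot $b$ of $\gamma(1)$, let $\Lambda(\gamma,b)$ be the path component of $T\gamma*[\gamma(1),b]$ in $\mathcal E$. It does not change under homotopies of $\gamma$ in $O$ with fixed ends.

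Let $b$ be a foot of $x\in O$. Suppose $\gamma$ ends at $x'$, that $b'$ is a foot of $x'$, and that $(x',b')$ is close to $(x,b)$. Sliding $x'$ to $x$, and $b'$ to $b$ in $\partial X$, gives
$$\Lambda(\gamma,b')=\Lambda(\gamma*[x',x],b). \tag{2.1}$$
The closeness required does not depend on $\gamma$.

Let $S\subset K$ be the set of endpoints in $K$ of paths $\gamma$ with $T\gamma$ split. It contains $x_0$. Points of the compact set $K$ near $\partial X$ have only one foot, so $S$ stays away from $\partial X$. Limits of feet are feet, so (2.1) shows that $S$ is closed. Hence $\Psi_z-q$ attains a maximum $M\ge0$ on $S$, say at $x=\gamma(1)$ with $T\gamma$ split.

Suppose $x\in U$. By (2.1), $\Lambda(\gamma,\cdot)$ is locally constant on the feet of $x$. Let $F_1$ be the set where it takes one of its values, and let $F_2$ be the remaining feet. Let $x'$ be a point of the corresponding seam near $x$. Then $T(\gamma*[x,x'])$ is split, again by (2.1). So either $x'\in S$ or $x'\notin K$, and in both cases $(\Psi_z-q)(x')\le M$. Theorem 1.4 now contradicts Definition 2.3. Hence $x\in\partial U$. ∎

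**LEMMA 2.5.** *Let $0<a\le1$ and $x\in X$. If $\Psi_z(x)>1-a^2$, then $|x-z|+d(x)<a$.*

**Proof.** Put $t=|x-z|$. Since $r\le1$, we have $t<a$. Moreover $t+d<t+1-\sqrt{t^2+1-a^2}$. The right side is non-decreasing in $t$ and equals $a$ at $t=a$. ∎

**THEOREM 2.6.** *Let $0<a\le1$ and suppose $\Psi_z(y)>1-a^2$. Then the segments from $y$ to its feet can be deformed into one another through exits lying in $B(z,a)$.*

**Proof.** Let $\mathcal E$ consist of the exits in $B(z,a)$. By Lemma 2.5, $T\gamma=\gamma$ is a rule on $O=\Omega\cap\{\Psi_z>1-a^2\}$, based at $y$. Take $U=B(z,1)$ and
$$q=\Psi_z(y)-\eta|x-z|^2,\qquad 0<\eta<\Psi_z(y)-(1-a^2).$$
Then $y\in K$, $K\cap\Omega\subset O$ and $K\cap\partial U=\emptyset$. On $K$ we have $|v|=(1-\eta)|x-z|/r<1$, and $-q$ is strictly convex. So $q$ is a barrier. By Theorem 2.4 the constant path is not split. ∎

We note a consequence, valid in every dimension, which resembles the two-piece property of Ros [R].

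**COROLLARY 2.7.** *For every open unit ball $B$, the set $B-\Omega$ is connected.*

**Proof.** Join two points of $B-\Omega$ by segments to the center $z$ of $B$. Every $x\in\Omega$ on these segments has $|x-z|+d(x)<1$, so $\Psi_z(x)>0$. By Theorem 2.6 its feet lie in a single component of $B-\Omega$. Assign that component to $x$, and assign to each point outside $\Omega$ its own component. The assignment is locally constant along the two segments. ∎

## 3. Exits of Small Diameter.

An exit in $B(y,1)$ may have diameter close to $2$. For self-maps we need more. In this section and the next, **$\mathcal E$ is the set of exits of diameter less than $1$.**

**THEOREM 3.1.** *There is an $n_0$ such that, for $n\ge n_0$ and every $y\in\Omega$, the segments from $y$ to its feet lie in one path component of $\mathcal E$.*

This follows from Proposition 4.1, which treats small $r(y)$, together with the next result.

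**PROPOSITION 3.2.** *For each $\epsilon_0\in(0,1)$ there is an $n_1$ such that the conclusion of Theorem 3.1 holds when $n\ge n_1$ and $r(y)\ge\epsilon_0$.*

**Proof.** The idea is that in high dimensions a single barrier can control many of the functions $\Psi_z$ at once. Put
$$c=\epsilon_0^2,\qquad h=\frac c8,\qquad N=\Big\lceil\frac2{h^2}\Big\rceil,\qquad \tau=\frac c{4N},\qquad \lambda=\frac{2\log(N+1)}{\tau}.$$
Note that $\tau\le h^2/2$.

Suppose the constant path $\sigma_0$ at $x_0=y$ is split. For $j\le N$ we construct points $x_j$, and split paths $\sigma_j$ ending at $x_j$, such that
$$\Psi_{x_i}(x_j)\ge c-(j-i)\tau\quad(i\le j),\qquad r(x_j)^2\ge c+\tfrac12jh^2. \tag{3.1}$$
The path $\sigma_j$ will be a concatenation of paths in $O_0,\dots,O_{j-1}$, where
$$O_j=\{x\in\Omega:\ |x-x_j|<2h,\ \ \Psi_{x_i}(x)>c/2\ \text{ for all } i\le j\}.$$
For $j=N$, (3.1) contradicts $r\le1$.

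Assume the construction has reached $j<N$. We first check that $T\gamma=\sigma_j*\gamma$ is a rule on $O_j$. Consider an exit $\sigma_j*\gamma*[x',b']$ as in Definition 2.2, and a point on its piece in $O_i$. That point is within $c/4$ of $x_i$. By Lemma 2.5, all later points are within $\sqrt{1-c/2}<1-c/4$ of $x_i$. The final segment has length less than $1$. So the exit has diameter less than $1$.

Take $U=B(x_j,h)$ and center $x_j$. Put $\ell_i(x)=2\langle x-x_j,x_j-x_i\rangle$ and
$$q=r(x_j)^2+\frac1\lambda\log\Big(\frac1{j+1}\sum_{i=0}^je^{\lambda\ell_i}\Big)-\frac\tau2|x-x_j|^2 .$$
Then $x_j\in K$, and $q\ge r(x_j)^2+\ell_i-\tau$ on $\overline U$ for each $i$. Hence, for $x\in K$,
$$\Psi_{x_i}(x)-\Psi_{x_i}(x_j)=\Psi_{x_j}(x)-r(x_j)^2-\ell_i(x)\ \ge\ -\tau. \tag{3.2}$$
Thus $\Psi_{x_i}\ge3c/4$ on $K$, and $K\cap\Omega\subset O_j$.

Let $p_i=e^{\lambda\ell_i}/\sum_ke^{\lambda\ell_k}$. At $x\in K$,
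$$rv=\sum_ip_i(x-x_i)-\frac\tau2(x-x_j).$$
Since $|x-x_i|\le(1-c/4)r$ and $r\ge c/2$, we get $|v|\le1-c/8$. With $\bar x=\sum p_ix_i$,
$$\operatorname{Hess}q=4\lambda\sum_ip_i(x_i-\bar x)\otimes(x_i-\bar x)-\tau I .$$
The sum is a non-negative form of trace at most $\sum p_i|x_i-x|^2\le1$. As $\frac c8I\le g_v\le I$, it follows that
$$\operatorname{tr}^v_P\operatorname{Hess}q\le\frac{32\lambda}c-(n-1)\tau .$$
This is negative once $n$ exceeds a number depending only on $\epsilon_0$. Then $q$ is a barrier.

Theorem 2.4 gives a split path $\sigma_{j+1}=\sigma_j*\gamma$ ending at a point $x_{j+1}\in K$ with $|x_{j+1}-x_j|=h$. Taking $i=j$ in (3.2) gives $r(x_{j+1})^2\ge r(x_j)^2+h^2-\tau$. Together with (3.2), this proves (3.1) for $j+1$. ∎

## 4. Inscribed Balls of Radius Close to One.

When $r(y)=\epsilon$ is small, Example 1.5 leaves only about $\epsilon^2/2$ to spare. The argument above then needs a dimension depending on $\epsilon$. To remove this dependence we use the large inscribed ball about $y$. Paths inside it can be straightened, and all feet lie outside its interior.

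**PROPOSITION 4.1.** *There are absolute constants $\epsilon_0>0$ and $n_2$ such that the conclusion of Theorem 3.1 holds when $n\ge n_2$ and $r(y)\le\epsilon_0$.*

**Proof.** Take $y=0$, and write $\epsilon=r(0)$, $s=|x|$, $\hat x=x/s$ and $\Psi=\Psi_0$. Let $D=B(0,1-\epsilon)\subset\Omega$. Fix
$$\delta=\tfrac1{100},\qquad L=6/\delta^2 .$$
All constants below, including the smallness required of $\epsilon$, are independent of $n$ and $X$. Since $r$ is $1$-Lipschitz,
$$r\le s+\epsilon,\qquad \Psi\le2\epsilon s+\epsilon^2. \tag{4.1}$$
Suppose the constant path is split. We shall raise the ratio $\Psi/(1-s)$ at the end of a split path, first to $1.9\,\epsilon$ and then to $L\epsilon$.

**Step 1. Straight paths.** On
$$O=\{x\in\Omega:\ \Psi>0,\ \ s<1-\epsilon+d\}$$
the segment $[0,x]$ is covered by $D$ and $B(x,d(x))$. Also $s+d<1$ there. So $T\gamma=[0,\gamma(1)]$ is a rule. Take
$$U=\{s<1,\ \ \Psi<1.9\,\epsilon(1-s)\},\qquad q=\epsilon^2(1-s^2/100).$$
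As in Theorem 2.6, $q$ is a barrier with center $0$, and $0\in K$.

On $K$ we have $\Psi\ge0.99\,\epsilon^2$, and so $1-s\ge0.52\,\epsilon$. If moreover $1-s\le\epsilon$, then $r-s=\Psi/(r+s)\le\epsilon^2$, and
$$s+r\le2-1.04\,\epsilon+\epsilon^2<2-\epsilon .$$
Thus $K\cap\Omega\subset O$. Theorem 2.4 gives a split segment $[0,x_1]$ with
$$\Psi(x_1)=1.9\,\epsilon(1-|x_1|),\qquad 1-|x_1|\ge\epsilon/2. \tag{4.2}$$
By (4.1), $|x_1|>1/3$. Put $e=\hat x_1$ and $u=\langle\hat x,e\rangle$.

**Step 2. A rule which keeps paths in a cone.** Let $u_0=\exp(-5/8)>0.535$. For a unit vector $e'$ with $\langle e,e'\rangle>u_0$, let $C(e')$ be the convex cone generated by the closed $\delta$-balls about $e$ and $e'$. Since
$$\arccos u_0+2\arcsin\delta<\pi/3,$$
any two vectors in $C(e')$ make an angle of at most $\pi/3$. Consequently
$$\text{every path in } C(e')\cap B(0,1)\text{ has diameter less than }1. \tag{4.3}$$

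Let $\Pi_{e'}$ be the nearest-point projection onto $C(e')$. It depends continuously on $e'$ and does not increase norms. In particular it maps $D\cup(X\cap C(e'))$ into $X\cap C(e')$. Now set
$$O=\{x\in\Omega\cap(D\cup B(e,\delta)):\ s>1/3,\ \ u>u_0,\ \ \Psi>0\}.$$
For a path $\gamma$ in $O$ from $x_1$ to $x$, define
$$T\gamma=\Pi_{\hat x}\circ([0,x_1]*\gamma).$$
This is a path from $0$ to $x$ in $X\cap C(\hat x)\cap B(0,1)$.

Let $b=x+d\nu$ be a foot of $x\in O$. We have $1-\epsilon\le|b|\le s+d<1$ and
$$|b|^2=(s+d)^2-sd\,|\nu-\hat x|^2 .$$
Hence $|b-\hat x|\le\sqrt{6\epsilon}+\epsilon<\delta/2$. For $(x',b')$ near $(x,b)$, the segment $[x',b']$ therefore lies in $C(\hat x')\cap B(0,1)$. By (4.3), $T$ is a rule. It sends the constant path to $[0,x_1]$.

**Step 3. The barrier.** Define
$$\varphi(s)=(1-s)-\frac{(1-s)^2}{50},\qquad w(u)=1+1.6\log u,\qquad Q=1.8\,\frac{\varphi(s)}{w(u)},$$
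so that $0<w\le1$ for $u_0<u\le1$. Take center $0$ and
$$q=\epsilon Q+\frac\epsilon{20}\big(1-\langle x,e\rangle\big)+\frac{\epsilon^2}{100},$$
$$U=\{1/3<s<1,\ \ u>u_0,\ \ w>1/L,\ \ \Psi<L\epsilon(1-s)\}.$$
On $\overline U$ the gradient of $Q$ and the operator norm of its Hessian are bounded by an absolute constant $C_0$. Writing $q_s$ for the radial derivative, we also have
$$q\ge1.728\,\frac{\epsilon(1-s)}w,\qquad -q_s\ge1.728\,\frac\epsilon w . \tag{4.4}$$

By (4.2), $x_1\in K$. No point of $K$ has $s=1$, because $q>0$. By (4.1) and (4.4), none has $s=1/3$ or $w=1/L$. Therefore
$$\Psi=L\epsilon(1-s)\qquad\text{on }K\cap\partial U. \tag{4.5}$$
If $x\in K-D$, then $\epsilon|x-e|^2/40\le q\le\Psi\le L\epsilon^2$, so $|x-e|<\delta$ for small $\epsilon$. Hence $K\cap\Omega\subset O$.

We now verify Definition 2.3 at $x\in K\cap U\cap\Omega$. By (4.1), $s<r\le s+\epsilon$, so $v=\hat x+O(\epsilon)$. Condition (i) holds because
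$$r^2(1-|v|^2)=\Psi-sq_s-\tfrac14|\nabla q|^2\ \ge\ \tfrac12\epsilon-O(\epsilon^2)>0 .$$

For (ii), suppose $v=\sum\theta_i\nu_i$ is a convex combination of foot directions. The feet lie outside $D$, so
$$(1-\epsilon)^2\le\sum\theta_i|x+d\nu_i|^2=s^2+2d\langle x,v\rangle+d^2=1-\frac{(2-r)\Psi-d\,s\,q_s}{r}.$$
Thus $(2-r)\Psi-d\,s\,q_s\le2\epsilon r$. Insert $\Psi\ge q$ and (4.4), and use $r=s+O(\epsilon)$. This gives
$$1.728\,\frac{1-s}w\le s+O(\epsilon). \tag{4.6}$$

On the vectors orthogonal to both $x$ and $e$, the Hessian of $Q$ equals $\mu I$, where
$$\mu=\frac{Q_s}s-\frac{uQ_u}{s^2}=\frac{1.8}{ws^2}\Big(s\varphi'+\frac{1.6\,\varphi}w\Big).$$
We have $\varphi'\le-0.96$, $\varphi\le1-s$ and $1.6/1.728<0.926$. So (4.6) gives
$$\mu\le\frac{1.8}{ws^2}\big(-0.034\,s+O(\epsilon)\big)\le-\frac1{20}.$$
Every hyperplane $P$ contains an $(n-3)$-dimensional space of such vectors. Hence
$$\operatorname{tr}_P\operatorname{Hess}Q\le-\frac{n-3}{20}+2C_0. \tag{4.7}$$

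It remains to bound the last term of (1.1), whose denominator may be small. Since
$$\operatorname{Hess}Q(\hat x,\hat x)=1.8\,\varphi''/w\le-0.07,$$
there is an absolute $\beta>0$ such that $\operatorname{Hess}Q(p,p)\le0$ whenever $|p-\hat x|\le\beta$. If instead $|p-\hat x|>\beta$, then for small $\epsilon$
$$1-|p|^2>|v|^2-|p|^2=|v-p|^2\ge\beta^2/4 .$$
In both cases that term is at most $4C_0/\beta^2$. As $\operatorname{Hess}q=\epsilon\operatorname{Hess}Q$, (4.7) proves (ii) for all $n\ge n_2$, with $n_2$ absolute.

By Theorem 2.4 and (4.5), there is a split path $\sigma$ in $X\cap C(e_2)\cap B(0,1)$ ending at a point $x_2\in O$, where $e_2=\hat x_2$ and
$$\Psi(x_2)=L\epsilon(1-|x_2|).$$

**Step 4. Conclusion.** Put $t=L\epsilon/3$ and $B'=B(te_2,1-t)\subset B(0,1)$. Then
$$\Psi_{te_2}(x_2)-\big(1-(1-t)^2\big)=\Psi(x_2)-2t(1-|x_2|)>0 .$$
By Theorem 2.6, the segments from $x_2$ to any two of its feet are joined by a family of paths in $X\cap B'$ from $x_2$ to $\partial X$.

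If $x\in B'-D$, then $2t(1-\langle x,e_2\rangle)<1-|x|^2\le2\epsilon$, and hence $|x-e_2|^2<2\epsilon/t=\delta^2$. So $B'\subset D\cup C(e_2)$.

Apply $\Pi_{e_2}$ to the family. The new paths lie in $X\cap C(e_2)\cap B(0,1)$. Their endpoints on $\partial X$ are unchanged, and by Step 2 so are the two segments. Prefix $\sigma$ to each path. By (4.3) we obtain a family in $\mathcal E$, which contradicts the fact that $\sigma$ is split. ∎

## 5. Collapsing to Codimension Two.

We first assemble the exits over a graph. There are two cases.

**(A)** $2d-d^2<a^2\le1$ on $X$. The **size** of a path is its greatest distance from its initial point.

**(B)** $n\ge n_0$, $a=1$, and $X$ is not a unit ball. The **size** of a path is its diameter.

In both cases, the segments from any $y\in\Omega$ to its feet are joined through exits of size less than $a$. This is Theorem 2.6 with $z=y$ in case (A), and Theorem 3.1 in case (B).

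**LEMMA 5.1.** *There are an open cover of $\mathbf R^n$ and a continuous non-decreasing function $\vartheta:[0,\infty)\to(0,a)$ with the following property. Let $\Gamma$ be a rectilinear graph, locally finite in $\mathbf R^n$ or in $\Omega$, with each edge contained in a member of the cover. Then there is a continuous map $F:\Gamma\times[0,1]\to\mathbf R^n$ such that:*

(i) *for $y\in\Omega$, $F(y,\cdot)$ is an exit from $y$ of size at most $\vartheta(|y|)$;*

(ii) *for $y\in\Omega$ in a neighborhood of $\partial X$, it is the segment to the unique foot of $y$;*

(iii) *for $y\notin\Omega$, it is constant.*

**Proof.** Let $N_0$ be the union of $\mathbf R^n-\Omega$ and an open normal collar in which feet are unique and $d<a/2$. On $N_0$ the paths described in (ii) and (iii) vary continuously.

Let $y\notin N_0$. Cover its feet by finitely many small connected open sets $V_k\subset\partial X$, each containing a foot $b_k$. Choose families of exits of size less than $a$ joining the segments $[y,b_k]$. By compactness their sizes are bounded away from $a$. Take a small ball $N_y$ about $y$, with closure in $\Omega$, such that all feet of its points lie in $\bigcup V_k$, and all segments from $N_y$ to $\bigcup V_k$ lie in $X$.

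Let $[y',y'']\subset N_y$ be an edge, with feet $b',b''$ chosen at its ends. Slide $[y',b']$ to some $[y,b_k]$, follow the chosen families, and slide to $[y'',b'']$. The initial points of these paths stay in $N_y$. By prefixing segments in $N_y$, we obtain a family of exits whose initial points run along the edge. If the $V_k$ and $N_y$ are small enough, the sizes have an upper bound less than $a$ which does not depend on the edge.

Take $N_0$ together with a locally finite collection of the $N_y$ covering its complement. Local finiteness gives $\vartheta$. Given $\Gamma$, choose a foot for each vertex in $\Omega$. Use the continuous family on the edges contained in $N_0$, and the construction above on the others. ∎

The proofs below introduce a bounded number of small errors. Near a point $x$, each is taken smaller than $(a-\vartheta(|x|+5))/20$. Note that $\vartheta$ is fixed before the graph is chosen.

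The **dual graph** of a triangulation joins the barycenter of each $n$-simplex to the barycenters of its $(n-1)$-faces. Its complement deformation retracts onto the $(n-2)$-skeleton by two radial projections, during which no point leaves its simplex. We call this retraction $\pi$.

**THEOREM 5.2.** *Let $n\ge4$ and $0<a\le1$, and suppose $2d-d^2<a^2$ on $X$. Then there is a continuous map $R$ from $X$ to an $(n-2)$-dimensional polyhedron in $\mathbf R^n$ with $|R(x)-x|<a$ for all $x$.*

**Proof.** Let $\Gamma$ be the dual graph of a sufficiently fine triangulation of $\mathbf R^n$, and apply Lemma 5.1 in case (A). Push $F(\cdot,1)$ slightly outwards and approximate it. This gives a map $f:\Gamma\to\mathbf R^n-X$ which is linear on the edges of a subdivision, with $|f(y)-y|\le\vartheta(|y|)$ up to a small error. Put
$$f_t(y)=y+t(f(y)-y).$$

Affine dependence of four points has codimension $n-2\ge2$. So, for a generic choice of $f$ on the vertices, any four vertices have affinely independent images at every time $t\in(0,1]$. Then every $f_t$ is an embedding.

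The map $(y,t)\mapsto(f_t(y),t)$ is therefore proper and locally bi-Lipschitz. The velocity $f(y)-y$ is a locally Lipschitz function on its image, and extends to a locally Lipschitz time-dependent vector field on $\mathbf R^n$. After multiplying by a cutoff equal to $1$ on that image, the field has length at most $\vartheta(|x|+1)$ at $x$, up to a small error.

Its time-one flow $\Phi$ satisfies $\Phi(\Gamma)=f(\Gamma)\subset\mathbf R^n-X$. Hence $\Phi^{-1}(X)$ misses $\Gamma$. The map $R=\pi\circ\Phi^{-1}$ moves $x\in X$ by at most $\vartheta(|x|+2)$ plus the small errors, and so by less than $a$. ∎

**THEOREM 5.3.** *There is an $n_0$ such that for $n\ge n_0$ there is a homotopy $R_t:X\to X$, with $R_0=\mathrm{id}$ and $R_1(X)$ contained in an $(n-2)$-dimensional polyhedron, satisfying $|R_t(x)-x|\le1$ for all $x,t$. The inequality is strict unless $X$ is a unit ball.*

**Proof.** A unit ball contracts to its center. Otherwise we are in case (B), and we may assume $n_0\ge5$.

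Choose a thin normal collar of $\partial X$, with coordinate $\ell\in[0,1]$ vanishing on $\partial X$. Extend $\ell$ by $1$ to the rest of $X$. Let $\pi_c$ be the retraction of $X$ onto $\{\ell\ge c\}$ along the collar, and set $X_1=\{\ell=1\}$.

Let $\Gamma$ be the dual graph of a sufficiently fine rectilinear triangulation of $\Omega$. With $F$ as in Lemma 5.1, put
$$G(y,t)=\pi_{\ell(y)/2}\big(F(y,t)\big).$$
Then $G(y,0)=y$ and $G(y,1)\notin X_1$. By Lemma 5.1(ii), $G$ is a proper map into $\Omega$. Extend it to $t\in[-1,2]$, constant in $t$ on the two added intervals.

Since $2\cdot2<n$, general position lets us approximate $G$ by a proper, locally bi-Lipschitz embedding of $\Gamma\times[-1,2]$ in $\Omega$ which is smooth on each edge times $[-1,2]$. We keep the name $G$ and the properties $G(y,0)=y$ and $G(y,1)\notin X_1$. Up to small errors, the arc $A_y=G(\{y\}\times[-1,2])$ has diameter at most $\vartheta(|y|)$.

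Let $\chi(t)$ be a cutoff equal to $1$ on $[0,1]$ and vanishing near $-1$ and $2$. The field $\chi\,\partial_tG$ on the image of $G$ extends to a locally Lipschitz vector field $V$ on $\Omega$. Each arc $A_y$ is invariant under its flow. By continuous dependence, every point of $A_y$ has a neighborhood whose trajectories, for times in $[-1,1]$, stay in $\Omega$ and within a small error of $A_y$.

Multiply $V$ by a cutoff with values in $[0,1]$, equal to $1$ on the image of $G$ and supported in the union of these neighborhoods. This only slows the trajectories down. Let $\Phi_t$ be the resulting flow. For $|t|\le1$, either $\Phi_t(x)=x$, or $x$ and $\Phi_t(x)$ lie within a small error of a single arc $A_y$.

Finally, $\Phi_1(y)=G(y,1)\notin X_1$ for $y\in\Gamma$. Thus $\Phi_{-1}(X_1)\subset\Omega-\Gamma$, and
$$R_1=\pi\circ\Phi_{-1}\circ\pi_1$$
maps $X$ into the $(n-2)$-skeleton of $\Omega$. Performing the three deformations in succession gives $R_t$. It moves $x$ by at most $\vartheta(|x|+2)$ plus the small errors, and so by less than $1$. ∎

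**REMARK 5.4. (Optimality).** Let $X$ be the closed unit ball, and suppose $R:X\to\mathbf R^n$ is continuous with $|R(x)-x|\le c<1$. The linear homotopy from the inclusion of $\partial X$ to $R|_{\partial X}$ avoids $B(0,1-c)$. By degree theory $R(X)$ contains that ball, and so has dimension $n$. Hence the constant $1$ cannot be lowered in any dimension.

**QUESTION 5.5.** Does Theorem 3.1 hold in every dimension? If so, the proof of Theorem 5.3 would give $c_n=1$ for all $n\ge5$.
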